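# FPT-Approximation of Cliquewidth within a Factor of 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cliquewidth is the number of labels needed to assemble a graph from single vertices by disjoint unions, joins, and relabelings. The published fixed-parameter tractable (FPT) approximation algorithms for it go through rankwidth, and their ratio is exponential in the optimum. We develop a refinement operation, resembling that of Fomin and Korhonen on branch decompositions of submodular functions, for cliquewidth expressions, where submodularity is not available. This gives two algorithms.

- Given an $n$-vertex graph $G$ and an integer $k$, the first runs in time $f(k)n^{O(1)}$ and returns a $\lfloor 3k/2\rfloor$-expression of $G$ or reports that the cliquewidth of $G$ exceeds $k$.
- If $G$ has no half-graph of order $\ell$, the second runs in time $f(k,\ell)n^{O(1)}$ and returns a $k$-expression whenever one exists.

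## 1 Introduction

Cliquewidth goes back to Courcelle, Engelfriet, and Rozenberg [8]. A *$k$-expression* builds a graph from single vertices with labels in $\{1,\dots,k\}$ by taking disjoint unions, adding all edges between two labels, and renaming labels (see the Appendix). The *cliquewidth* $\mathrm{cw}(G)$ is the least $k$ for which $G$ has a $k$-expression.

Algorithms on graphs of small cliquewidth, such as those of [10], take an expression as input, and their running times depend on its number of labels. Oum and Seymour [22] showed how to find an expression in FPT time, but with $2^{O(\mathrm{cw}(G))}$ labels. Later work made this much faster and left open whether the exponential loss can be avoided. We show that it can.

**Approximating cliquewidth.** Throughout, $f$ denotes a computable function.

**Theorem 1.** *There is an algorithm that, given an $n$-vertex graph $G$ and an integer $k$, runs in time $f(k)n^{O(1)}$ and returns a $\lfloor 3k/2\rfloor$-expression of $G$ or correctly reports that $\mathrm{cw}(G)>k$. If only the answer "$\mathrm{cw}(G)\le 3k/2$" or "$\mathrm{cw}(G)>k$" is required, the time is $f(k)n^2$.*

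Max-Cut, Edge Dominating Set [13], and Hamiltonian Cycle [2] can be solved in time $n^{O(k)}$ when a $k$-expression is supplied. Theorem 1 removes that assumption.

**Corollary 2.** *These three problems can be solved in time $f(k)n^{O(k)}$ on graphs of cliquewidth $k$, given only the graph.*

**Exact cliquewidth.** A *half-graph of order $\ell$* in $G$ consists of distinct vertices $u_1,\dots,u_\ell,v_1,\dots,v_\ell$ such that $u_iv_j$ is an edge exactly when $i\le j$. Other pairs are unrestricted.

**Theorem 3.** *There is an algorithm that, given integers $k,\ell$ and an $n$-vertex graph $G$ with no half-graph of order $\ell$, runs in time $f(k,\ell)n^{O(1)}$ and returns a $k$-expression of $G$ or correctly reports that $\mathrm{cw}(G)>k$. The decision alone takes time $f(k,\ell)n^2$.*

Classes that exclude a half-graph are called *edge-stable*. They include the classes of bounded treewidth, and also dense classes such as their complements.

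Our functions $f$ are enormous, and we do not claim that $3/2$ is the best possible ratio.

### 1.1 Previous work

Computing cliquewidth is NP-hard [12]. Bonnet [5] recently proved that approximating it within any constant factor is NP-hard as well. Hence $f$ in Theorem 1 cannot be a polynomial unless P = NP. Polynomial-time recognition is known for cliquewidth at most three [6]. Espelage, Gurski, and Wanke [11] decide cliquewidth in linear time on graphs of bounded treewidth, which is the closest predecessor of Theorem 3.

| Reference | Labels used when $\mathrm{cw}(G)\le k$ | Time |
|---|---|---|
| Oum and Seymour [22] | $2^{3k+2}-1$ | $f(k)n^9\log n$ |
| Oum [20] | $8^k-1$ | $f(k)n^3$ |
| Hliněný and Oum [16] | $2^{k+1}-1$ | $f(k)n^3$ |
| Fomin and Korhonen [14] | $2^{2k+1}-1$ | $2^{2^{O(k)}}n^2$ |
| Korhonen and Sokołowski [18] | $2^{k+1}-1$ | $f(k)n^{1+o(1)}+O(m)$ |
| Theorem 1 | $\lfloor 3k/2\rfloor$ | $f(k)n^{O(1)}$ |

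*Table 1: FPT approximations of cliquewidth on graphs with $n$ vertices and $m$ edges.*

All earlier entries of Table 1 compute a rank decomposition and convert it. Cliquewidth can be exponential in rankwidth [7, 21], so the exponential bound for this conversion is unavoidable. NLC-width [17] and module-width [23] are closer to cliquewidth, but the known inequalities lose a factor of 2. Through those inequalities, even an exact algorithm for either parameter would guarantee only $2k$ labels. To go below 2, we work with the cliquewidth operations themselves.

Our refinement operation resembles that of [14]. Its goal, an optimal decomposition that rarely alternates between the sides of a cut, follows the dealternation lemmas for treewidth [4] and rankwidth [18]. Pausing each side at a minimum is the idea behind the typical sequences of Bodlaender and Kloks [3]. Descriptions of expressions by nested partitions appear in [9, 15]. Section 5 is a form of graph reduction [1].

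**Organization of the paper.** Section 2 outlines the framework and Section 3 fixes notation. Sections 4 and 5 develop its combinatorial and algorithmic parts. Sections 6 and 7 prove Theorems 1 and 3.

## 2 Overview of the framework

### 2.1 Combinatorial framework

Fomin and Korhonen improve a decomposition by restricting it to each part of a partition and reconnecting the restrictions. For a suitably minimal partition, submodularity shows that the width does not increase.

We perform a similar operation along a path in the tree of an expression. The partition is a cut $(X,Y)$ across which adjacency is determined by boundedly many colors. Each subtree hanging from the path is restricted to $X$ and to $Y$. We then attach all restrictions of one side before those of the other.

The following observation replaces submodularity. If a vertex of $X$ shares a label with a vertex of $Y$, their neighborhoods among the vertices still to come are determined by colors. We call such vertices *regular*. Suppose that labels of regular vertices are neither created nor merged along the path. Every other label belongs to just one side, so we can pause one side where it uses the fewest labels while we build the other. This reduces the alternation between $X$ and $Y$ without using more labels.

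### 2.2 Algorithmic framework

When the alternation is bounded, the two sides of an expression meet in boundedly many places. One side can then be exchanged for any graph that offers the same partial expressions, up to logical equivalence. We start from the expression with exponentially many labels given by [14] and use such exchanges to shrink the graph to bounded size. We solve the small instance by brute force and undo the exchanges.

### 2.3 Applications

The remaining obstacle is that an expression may keep creating separate labels for regular vertices that have the same future neighbors. Delaying their merger can be useful, because it may let the two operands of a later union share more labels.

In Section 6 we forbid all such delays and prove that this costs a factor of at most $3/2$. In Section 7 we show that if delays are useful again and again, the graph contains a large half-graph.

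## 3 Notation

Graphs are finite and simple, and $V=V(G)$. We write $u\sim v$ for adjacency, so always $v\not\sim v$. A set is *complete* to another set if each vertex of the first is adjacent to each vertex of the second.

Vertices $u,v\in A$ are *twins in $A$* if $N(u)\setminus A=N(v)\setminus A$. The equivalence classes of this relation are the *twin classes* of $A$. Twins in $A$ are twins in every superset of $A$.

For a partition $P$, let $P(v)$ be the class of $v$ and let $P|A$ be the restriction to $A$. We write $P\preceq P'$ if each class of $P$ lies inside a class of $P'$. The ground set of $P'$ may be larger.

**Definition 3.1 (Derivation).** Let $T$ be a rooted tree with leaf set $V$ in which every internal node has two children. Let $V_t$ be the set of leaves below a node $t$. An edge of $G$ *crosses at* the lowest common ancestor of its ends. A *derivation* on $T$ assigns to each node $t$ a partition $P_t$ of $V_t$ such that:

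- **(D1)** $P_s\preceq P_t$ whenever $s$ is a child of $t$;
- **(D2)** $P_t(u)$ is complete to $P_t(v)$ whenever the edge $uv$ crosses at $t$.

Its *width* is $\max_t|P_t|$.

**Proposition 3.2** (cf. [9, 15]). *A graph has a $k$-expression if and only if it has a derivation of width at most $k$. A derivation can be converted to an expression in polynomial time.*

The Appendix contains a proof. For a node $t$ with parent $p$, put $R_t=P_p|V_t$. At the root put $R_t=\{V\}$. Then $P_t\preceq R_t$.

**Observation 3.3.** *Vertices in one class of $R_t$ are twins in $V_t$.*

*Proof.* Suppose $u,u'$ share a class of $R_t$ and $u\sim v$ with $v\notin V_t$. The edge $uv$ crosses at a proper ancestor of $t$, where $u,u'$ share a class. By (D2), $u'\sim v$. ∎

A derivation is *eager* if every $R_t$ is exactly the partition of $V_t$ into twin classes.

An *$r$-colored cut* is a bipartition $(X,Y)$ of $V$ with a coloring $c:V\to\{1,\dots,r\}$ such that no color occurs on both sides, and the adjacency of $x\in X$ and $y\in Y$ depends only on $c(x)$ and $c(y)$.

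A *side assignment* maps each node of $T$ to $X$ or $Y$, sending each leaf to its own side. An edge of $T$ is *switching* if its ends get different sides. The *alternation* of $T$ is the least possible number of switching edges. An optimal assignment can be found by dynamic programming on $T$.

## 4 Combinatorial results

Fix an $r$-colored cut, a derivation of width at most $k$, an optimal side assignment, and a leaf-to-root path $t_0,\dots,t_h$. Write
$$A_i=V_{t_i},\qquad P_i=P_{t_i},\qquad R_i=R_{t_i},\qquad S_i=A_i\setminus A_{i-1}.$$
The *steps* of an interval $[a,b]$ of indices are $a+1,\dots,b$. Step $i$ is *active* if the subtree rooted at $t_i$ has more switching edges than the subtree rooted at $t_{i-1}$.

### 4.1 Refinement operation

**Definition 4.1 (Regular vertex).** A vertex $v\in A$ is *regular in $A$* if any two vertices of the same color outside $A$ are both adjacent or both nonadjacent to $v$.

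Regularity passes to twins and to supersets of $A$. If $x\in X$ and $y\in Y$ are twins in $A$, then both are regular. Indeed, two outside vertices of the same color agree on $x$ if they lie in $Y$, and agree on $y$ if they lie in $X$.

Thus each class of $R_i$ is either *regular*, with all its vertices regular in $A_i$, or *irregular*, with none. An irregular class lies inside $X$ or inside $Y$. Let $\alpha_i$ and $\beta_i$ be the numbers of irregular classes of $R_i$ inside $X$ and $Y$, respectively.

**Definition 4.2 (Steady, calm, and parkable intervals).** An interval $[a,b]$ is *steady* if:

- **(C1)** every color occurring outside $A_a$ also occurs outside $A_b$;
- **(C2)** for each $i\in[a,b]$, every regular class of $R_i$ contains exactly one regular class of $R_a$.

In a steady interval, the regular classes of $R_a$ are called *anchors*. If $v$ is regular in $A_i$, its *anchor* is the one contained in $R_i(v)$. This is also the anchor contained in $R_b(v)$, so it does not depend on $i$.

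A steady interval is *calm* if, in addition:

- **(C3)** whenever $u,v\in A_b$ are nonadjacent (possibly equal) and $u$ is regular in $A_b$, there are nonadjacent $u_0,v_0\in A_a$ such that $u_0$ lies in the anchor of $u$, $c(u_0)=c(u)$, and $c(v_0)=c(v)$.

An interval $[a,b]$ is *parkable* if one of the sequences $\alpha,\beta$ attains its minimum over $[a,b]$ at $a$, and the other attains its minimum at $b$.

Under (C2), containment gives a bijection between the regular classes at any two indices. It follows that subintervals of steady intervals are steady, and subintervals of calm intervals are calm.

To *restrict* a subtree to $X$, we keep its leaves in $X$ and those internal nodes both of whose children have a leaf in $X$ below them. The ancestor relation is preserved. Restriction to $Y$ is defined in the same way.

**Definition 4.3 (Refinement).** Let $[a,b]$ be calm and parkable, with $a<b$. After possibly exchanging $X$ and $Y$, assume that $\alpha_a$ and $\beta_b$ are the minima. Remove $t_{a+1},\dots,t_b$ and the subtrees hanging from them with leaf sets $S_{a+1},\dots,S_b$. Above $t_a$, build a new path that attaches the restrictions of these subtrees in the order
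$$S_{a+1}\cap Y,\ \dots,\ S_b\cap Y,\ S_{a+1}\cap X,\ \dots,\ S_b\cap X,$$
skipping empty sets. The last new node takes the place of $t_b$. The resulting tree is the *refinement* of $T$ on $[a,b]$.

### 4.2 Improving refinement

**Lemma 4.4.** *The refinement carries a derivation of width at most $k$, computable in polynomial time. If the original derivation is eager, so is the new one.*

We postpone the proof to Section 4.3. The following theorem, proved in Section 4.4, is the main combinatorial result. Put
$$L_0=(kr^2+1)\,2^{k+4}.$$

**Theorem 4.5.** *Given a steady interval with at least $L_0$ active steps, one can find in polynomial time a derivation of width at most $k$ with smaller alternation. If the original derivation is eager, so is the new one.*

Two counting facts will help us find such intervals.

**Observation 4.6.** *If the alternation is at least $2^{L+1}$, one can find in polynomial time a leaf-to-root path with at least $L$ active steps.*

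*Proof.* Let $w(t)$ count the switching edges in the subtree rooted at $t$. Descend from the root, always moving from $t$ to a child $s$ of maximum $w(s)$. Then $w(t)+2\le 2(w(s)+2)$. The value $w+2$ is $2$ at the leaf and changes only at active steps. ∎

**Observation 4.7.** *If an interval is covered by $g$ subintervals, each with at most $L$ active steps, then it has at most $g(L+1)$ active steps.*

*Proof.* A step $i$ that is a step of none of the subintervals is the left endpoint of one of them. ∎

### 4.3 Proof of Lemma 4.4

**Lemma 4.8.** *Suppose $[a,b]$ satisfies (C1), and let $H,H'$ be sets between $A_a$ and $A_b$.*

1. *Two vertices regular in $H$ are twins in $H$ if and only if they are twins in $A_b$.*
2. *If $H\cap X=H'\cap X$, then for vertices of $H\cap X$, being regular and being twins mean the same in $H$ as in $H'$. The analogous statement holds for $Y$.*

*Proof.* The same colors occur outside $H$, $H'$, and $A_b$.

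For (1), each vertex outside $H$ has the same color as a vertex outside $A_b$, and a regular vertex treats the two alike.

For (2), a vertex of $X$ always treats equally colored vertices of $Y$ alike. Hence its regularity depends only on $X\setminus H$. Whether two vertices of $X$ are twins depends only on $X\setminus H$ and on the set of colors in $Y\setminus H$. ∎

Now let $[a,b]$ be calm. For $i,j\in[a,b]$ put
$$H_{i,j}=(A_i\cap X)\cup(A_j\cap Y).$$
Let $R_{i,j}$ be the partition of $H_{i,j}$ with the following classes:

- the irregular classes of $R_i$ inside $X$;
- the irregular classes of $R_j$ inside $Y$;
- for each anchor, the set of all remaining vertices with that anchor.

In particular, $R_{i,i}=R_i$.

By Lemma 4.8(2), classes of the first two kinds consist of twins in $H_{i,j}$, and the remaining vertices are exactly those regular in $H_{i,j}$. Vertices with the same anchor share a class of $R_b$, so they are twins in $H_{i,j}$ by Lemma 4.8(1). Thus every class of $R_{i,j}$ consists of twins in $H_{i,j}$.

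If the derivation is eager, the converse holds too. Irregular twins in $H_{i,j}$ lie on the same side and are twins in $A_i$ or in $A_j$, according to that side. Regular twins share a class of $R_b$ and hence an anchor. So in the eager case, $R_{i,j}$ is the partition into twin classes.

The next lemma performs the $X$-part of step $i$ while $Y$ is paused at index $j$.

**Lemma 4.9.** *For $a<i\le b$ and $a\le j\le b$, there is a partition $P^X_{i,j}$ of $H_{i,j}$ such that:*

1. *its restriction to $H_{i-1,j}$ is $R_{i-1,j}$, its restriction to $S_i\cap X$ is $P_i|(S_i\cap X)$, and $P^X_{i,j}\preceq R_{i,j}$;*
2. *$|P^X_{i,j}|\le |P_i|-\beta_i+\beta_j$;*
3. *if $s\in S_i\cap X$ is adjacent to $v\in H_{i-1,j}$, then their classes are complete to each other.*

*Proof.* For each class $K$ of $P_i$, define
$$K^*=(K\cap X)\cup\{y\in A_j\cap Y:\ y\text{ is regular in }A_j\text{ and its anchor lies in }K\}.$$
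Let $P^X_{i,j}$ consist of the nonempty sets $K^*$ and the irregular classes of $R_j$ inside $Y$. Each anchor lies in exactly one class of $P_i$, so this is a partition of $H_{i,j}$.

(1) The set $K\cap A_{i-1}$ is empty or a class of $R_{i-1}$. It contains one anchor if it is a regular class, and none otherwise. This gives the first restriction, and the second is immediate.

Let $Q$ be the class of $R_i$ containing $K$. If $Q$ is irregular, then $K$ contains no anchor and $K^*\subseteq Q\cap X$. If $Q$ is regular, all vertices of $K^*$ have the anchor contained in $Q$. Hence $P^X_{i,j}\preceq R_{i,j}$.

(2) Each of the $\beta_i$ irregular classes of $R_i$ inside $Y$ contains a class $K$ of $P_i$, and for this class $K^*=\emptyset$.

(3) Let $K=P_i(s)$. Take $u\in K^*$ and a vertex $v'$ in the new class of $v$. We show that $u\sim v'$.

*Case 1: $v'\in Y$.* The vertices $v,v'$ share a class of $R_{i-1,j}$, so $s\sim v'$.

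Suppose $u\in X$, so that $u\in K$. If $v'\in A_a$, the edge $sv'$ crosses at $t_i$, and (D2) gives $u\sim v'$. Otherwise (C1) provides a vertex $y\notin A_b$ with $c(y)=c(v')$. Then $s\sim y$. Since $u,s$ are twins in $A_i$, we get $u\sim y$, and therefore $u\sim v'$.

Suppose $u\in Y$, so that the anchor of $u$ lies in $K$. If $u\not\sim v'$, then (C3) provides nonadjacent $u_0\in K$ and $v_0\in A_a$ with $c(v_0)=c(v')$. But then $sv_0$ is an edge crossing at $t_i$, and (D2) gives $u_0\sim v_0$, a contradiction.

*Case 2: $v'\in X$.* Let $K'=P_i(v')$, so that $v\in (K')^*$. We claim that $s$ has a neighbor in $K'\cap A_{i-1}$. If $v\in X$, then $v$ is such a neighbor. If $v\in Y$, the anchor of $v$ lies in $K'\cap A_a$. Its vertices share a class of $R_{i-1,j}$ with $v$, so they are adjacent to $s$.

By (D2), $K$ is complete to $K'$. This settles the case $u\in X$. If $u\in Y$, apply (C3) to the pair $(u,u)$ to obtain $u_0\in K$ with $c(u_0)=c(u)$. Then $u_0\sim v'$, and hence $u\sim v'$. ∎

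Symmetrically, there is a partition $P^Y_{i,j}$ for adding $S_j\cap Y$ to $H_{i,j-1}$. It has at most $|P_j|-\alpha_j+\alpha_i$ classes.

*Proof of Lemma 4.4.* Give each node of a restricted subtree the restriction of its old partition. This preserves (D1), (D2), and the width bound inside that subtree.

Give the new path node that attaches $S_j\cap Y$ the partition $P^Y_{a,j}$. Give the one that attaches $S_i\cap X$ the partition $P^X_{i,b}$. Keep all other partitions. We have
$$R_a\preceq P^Y_{a,a+1}\preceq R_{a,a+1}\preceq\dots\preceq R_{a,b}\preceq P^X_{a+1,b}\preceq R_{a+1,b}\preceq\dots\preceq R_b .$$
Together with Lemma 4.9(1), this proves (D1), also when empty steps are skipped. Lemma 4.9(3) proves (D2) on the new path. Since $\alpha_a$ and $\beta_b$ are minima, Lemma 4.9(2) bounds the width by $k$.

Suppose the original derivation is eager. We must check that twins at any node share a class at its parent. For $t_a$ and the new path nodes, this holds because each $R_{i,j}$ is the partition into twin classes.

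A node of a subtree restricted to $X$ has leaf set $V_s\cap X$ for some old node $s$, chosen so that the partition at the new parent restricts to $R_s|(V_s\cap X)$. Twins in $V_s\cap X$ are twins in $V_s$, so they share a class of $R_s$. The argument for $Y$ is the same, and all other nodes are unaffected. ∎

### 4.4 Proof of Theorem 4.5

For an index $i$ of the steady interval, consider the set of triples
$$(\text{anchor of }u,\ c(u),\ c(v)),$$
where $u,v\in A_i$ are nonadjacent and $u$ is regular in $A_i$. This set only grows with $i$ and has at most $kr^2$ elements. A subinterval on which it is constant is calm. Hence at most $kr^2+1$ calm intervals cover the given interval.

Next we show that any interval with $\min\alpha\ge k+1-d$ is covered by at most $2^{d+1}-2$ parkable subintervals. We use induction on $d$. For $d=0$ the interval is empty.

For a nonempty interval, let $p$ and $q$ be the first and last indices at which $\alpha$ or $\beta$ attains its minimum. If $[p,q]$ is not parkable, the same sequence is minimum at both $p$ and $q$. The other sequence is minimum at some $z\in[p,q]$, so $[p,z]$ and $[z,q]$ are parkable. Before $p$ and after $q$, the minimum of $\alpha$ is strictly larger, and induction applies to these two parts. In total we use at most $2+2(2^d-2)=2^{d+1}-2$ intervals.

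Taking $d=k+1$, we cover the steady interval by fewer than $L_0/4$ calm parkable intervals. By Observation 4.7, one of them has at least four active steps. Refine on it and apply Lemma 4.4.

The refinement removes at least four switching edges. Assign side $Y$ to the subtrees restricted to $Y$ and to the path nodes attaching them, and do likewise for $X$. At most three new edges are switching: one at each end of the new path and one between its two parts. So the alternation decreases. All these constructions take polynomial time. ∎

## 5 Algorithmic properties of refinement

We encode a derivation of width at most $k$ as a relational structure on the nodes of $T$. It has the child relation, a predicate marking the vertices of $G$, and the edge relation of $G$. Further unary predicates specify a map $\pi_s:\{1,\dots,k\}\to\{1,\dots,k\}$ at each node $s$.

A vertex has number $1$ at its leaf. If it has number $i$ at $s$, it has number $\pi_s(i)$ at the parent of $s$. The classes of $P_t$ are the sets of vertices with equal numbers at $t$. By (D1), every derivation of width at most $k$ has such an encoding.

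The statement "$v$ has number $i$ at $t$" is expressible in monadic second-order logic (MSO), by quantifying over the numbers along the path from $v$ to $t$. Consequently, so are being an encoding of a derivation and being eager.

**Definition 5.1 (Refinable family).** Let $\mathcal D$ be a family of pairs consisting of a graph and a derivation of it of width at most $k$. For an MSO sentence $\varphi$ and a function $N$, the family is *$(\varphi,N)$-refinable* if:

1. the finite models of $\varphi$ are exactly the encodings of members of $\mathcal D$;
2. given a member and an $r$-colored cut for which the alternation exceeds $N(r)$, one can find in polynomial time a member with the same graph and smaller alternation.

**Theorem 5.2.** *Let $\mathcal D$ be $(\varphi,N)$-refinable. Given a $\kappa$-expression $\Psi$ of $G$, one can decide whether $G$ has a derivation in $\mathcal D$ in time $F\cdot|\Psi|$, and find one in time $F\cdot|\Psi|^{O(1)}$. Here $F$ is computable from $k$, $\kappa$, $\varphi$, and $N(\kappa+2^\kappa)$.*

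The *$q$-type* of a structure is the set of MSO sentences of quantifier rank at most $q$ that it satisfies. We use the following standard facts.

**Proposition 5.3** (see [19]). *Over a finite relational vocabulary, the number of $q$-types has a computable finite bound, and equality of the $q$-types of two finite structures is decidable. The $q$-type of a disjoint union is determined by those of its two parts. The $q$-type after a fixed quantifier-free redefinition of the relations is determined by the $q$-type before it.*

### 5.1 Replacing a subexpression

Let $q$ be the quantifier rank of $\varphi$, and let $\nu=N(\kappa+2^\kappa)$. Let $H$ be a graph with labels in $\{1,\dots,\kappa\}$.

A *fragment over $H$* is a structure consisting of $V(H)$ and at most $|V(H)|+\nu$ further elements. Its vertex predicate, edges, and labels are those of $H$. It also has an arbitrary child relation, arbitrary map predicates, and arbitrary unary predicates $\mathrm{Low}_j,\mathrm{High}_j$ for $1\le j\le\nu$.

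The *signature* of $H$ is the set of $q$-types of its fragments. Signatures can be compared by brute force, and their number has a computable bound $\sigma$.

From now on, expressions may contain labeled graphs as constants. We write $C[H]$ for the graph generated by an expression with a distinguished constant $H$.

**Lemma 5.4.** *Suppose $H$ and $H'$ have the same signature. A derivation of $C[H]$ in $\mathcal D$ can be turned into a derivation of $C[H']$ in $\mathcal D$. This takes polynomial time plus a brute-force search through the fragments over $H'$.*

*Proof.* Let $X=V(H)$ and let $Y$ be the remaining vertices. The operations of $C$ treat equally labeled vertices of $H$ alike. So $C$ alone determines:

- the graph induced on $Y$;
- for each $y\in Y$, the set $I(y)$ of labels of $H$ to which $y$ becomes adjacent;
- the pairs of labels of $H$ that are later joined to each other.

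Color $X$ by labels and $Y$ by the sets $I(y)$. This is a $(\kappa+2^\kappa)$-colored cut. Reduce the alternation to at most $\nu$, and take an optimal side assignment. Delete the switching edges, marking the lower and upper ends of the $j$-th one with $\mathrm{Low}_j$ and $\mathrm{High}_j$.

Suppose $z$ internal nodes are assigned to $X$. Of their $2z$ children, at most $z+|X|$ are assigned to $X$ and at most $\nu$ are assigned to $Y$. Hence $z\le|X|+\nu$. The $X$-side, equipped with the edges and labels of $H$, is therefore a fragment $\mathcal F$ over $H$. Let $\mathcal Y$ be the $Y$-side with its colors.

The encoding is recovered from the disjoint union of $\mathcal F$ and $\mathcal Y$ by a quantifier-free redefinition. It restores the tree edges from the marks, and adds the graph edges that $C$ prescribes through labels and colors.

Choose a fragment over $H'$ with the same $q$-type as $\mathcal F$, and apply the same construction to it and $\mathcal Y$. The resulting structure has graph $C[H']$. It satisfies $\varphi$ by Proposition 5.3. ∎

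### 5.2 General algorithm

*Proof of Theorem 5.2.* Process $\Psi$ from the leaves upward. Maintain a table containing one labeled graph for each signature seen so far.

At each operation, the operands have already been replaced by copies of table entries. Evaluate the operation to obtain a labeled graph $H$. If its signature is in the table, replace $H$ by a copy of the stored graph. Otherwise add $H$ to the table.

A new entry is at most twice as large as the largest earlier one. So all entries have at most $2^\sigma$ vertices, and the time for each operation is bounded by a computable function of the parameters.

By Lemma 5.4, applied in both directions, no replacement changes whether the generated graph has a derivation in $\mathcal D$. At the root the graph has at most $2^\sigma$ vertices, and we decide by brute force.

To construct a derivation of $G$, undo the replacements in reverse order using Lemma 5.4. Each intermediate graph has $O(2^\sigma|\Psi|)$ vertices. Each search through fragments involves only graphs with at most $2^{\sigma+1}$ vertices. ∎

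## 6 Approximating cliquewidth

We first bound the cost of eagerness and then show that eager derivations form a refinable family.

**Lemma 6.1.** *If $G$ has a derivation of width at most $k$, it has an eager derivation of width at most $\lfloor3k/2\rfloor$ on the same tree.*

*Proof.* Let $t$ be an internal node whose children have leaf sets $A$ and $B$. The *traces* of a class $K\in P_t$ are the nonempty sets among $K\cap A$ and $K\cap B$. By Observation 3.3, each trace lies inside a twin class of $A$ or of $B$.

Call $K$ *matched* if it has two traces and both are whole twin classes. Let $P'_t$ consist of the matched classes, together with all twin classes of $A$ and of $B$ that are not contained in a matched class.

Each class of $P'_t$ consists of twins in $V_t$, and $P'_t$ restricts to the twin partitions of $A$ and $B$. This gives (D1) and eagerness.

For (D2), take an edge $uv$ with $u\in A$ and $v\in B$, and let $Q,Q'$ be their new classes.

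- If both are matched, they are complete to each other by the original (D2).
- If neither is matched, they are twin classes of $A$ and of $B$ with an edge between them, so they are complete to each other.
- If only $Q$ is matched, each $v'\in Q'$ is adjacent to $u$. The original (D2), applied to $uv'$, makes $Q$ complete to $\{v'\}$. The remaining case is symmetric.

To count the classes of $P'_t$, charge each matched class to itself. Every other class is a union of traces of unmatched classes of $P_t$. If it is a single trace, charge $1$ to the corresponding class. Otherwise charge $1/2$ to each of two corresponding classes.

An unmatched class has at most two traces, and at most one of them is a whole twin class. It therefore receives at most $3/2$. Hence $|P'_t|\le\frac32|P_t|$. ∎

**Lemma 6.2.** *The family of eager derivations of width at most $k$ is $(\varphi,N)$-refinable, with $\varphi$ and $N$ computable from $k$.*

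*Proof.* Definability was observed in Section 5. Put $L=(r+1)(k+1)(L_0+1)$ and $N(r)=2^{L+1}$. If the alternation exceeds $N(r)$, Observation 4.6 gives a path with at least $L$ active steps.

The set of colors outside $A_i$ only shrinks. So at most $r+1$ intervals satisfying (C1) cover the path.

Within such an interval, eagerness and Lemma 4.8(1) show that distinct regular classes never merge. Their number is therefore nondecreasing, and it is at most $k$. A subinterval on which this number is constant satisfies (C2).

Thus at most $(r+1)(k+1)$ steady intervals cover the path. By Observation 4.7, one has at least $L_0$ active steps, and Theorem 4.5 applies. ∎

The initial expression comes from the following result.

**Proposition 6.3** (Fomin and Korhonen [14]). *Given an $n$-vertex graph $G$ and an integer $k$, one can in time $2^{2^{O(k)}}n^2$ find a $(2^{2k+1}-1)$-expression of $G$ or conclude that $\mathrm{cw}(G)>k$.*

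*Proof of Theorem 1.* Apply Proposition 6.3. If it returns an expression, apply Theorem 5.2 to the family of eager derivations of width at most $\lfloor3k/2\rfloor$. This family is refinable by Lemma 6.2.

If $G$ has no such derivation, then $\mathrm{cw}(G)>k$ by Proposition 3.2 and Lemma 6.1. Otherwise Proposition 3.2 converts the derivation to a $\lfloor3k/2\rfloor$-expression. The two running times are those of Theorem 5.2. ∎

## 7 Exact cliquewidth without large half-graphs

**Lemma 7.1.** *The family of derivations of width at most $k$ of graphs with no half-graph of order $\ell$ is $(\varphi,N)$-refinable, with $\varphi$ and $N$ computable from $k$ and $\ell$.*

Theorem 3 follows from this lemma, Theorem 5.2, and Propositions 3.2 and 6.3. The rest of the section proves the lemma.

Excluding a half-graph of order $\ell$ is a first-order property, so the family is definable. Put
$$B=4k\ell+1,\qquad L=(r+1)(B^{k+1}L_0+1),\qquad N(r)=2^{L+1}.$$
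Suppose the alternation exceeds $N(r)$. By Observations 4.6 and 4.7, some path has an interval that satisfies (C1) and has at least $B^{k+1}L_0$ active steps. We will change the partitions, keeping the tree, so that a subinterval with at least $L_0$ active steps becomes steady.

### 7.1 Blocks and leaders

Let $\theta(a,b)\le k$ be the number of classes of $R_b$ that contain a vertex regular in $A_a$. Passing to a subinterval cannot decrease $\theta$.

Divide the interval into $B$ consecutive *blocks*, sharing endpoints, each with at least $B^kL_0$ active steps. If some block has a larger value of $\theta$ than the whole interval, move to that block and repeat with the exponent reduced by one. This happens at most $k$ times.

We obtain indices $z_0<\dots<z_B$ such that each block $[z_{j-1},z_j]$ has at least $L_0$ active steps and
$$\theta(z_{j-1},z_j)=\theta(z_0,z_B)=:\theta .$$

Choose $\theta$ vertices that are regular in $A_{z_0}$ and lie in distinct classes of $R_{z_B}$. Call them *leaders*. They lie in distinct classes throughout $[z_0,z_B]$, so they account for all classes counted by $\theta(z_j,z_{j+1})$. Hence:

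$(\ast)$ *For $j<B$, every vertex regular in $A_{z_j}$ shares a class of $R_{z_{j+1}}$ with a leader.*

For a vertex $v$ regular in $A_{z_{B-1}}$, let $\lambda(v)$ be the unique leader in $R_{z_B}(v)$. This is necessarily the leader given by $(\ast)$. For a leader $v$ we have $\lambda(v)=v$.

### 7.2 Conflicts

We would like to move each regular vertex to its leader's class immediately. The following configuration is the only obstruction.

**Definition 7.2 (Conflict).** A *conflict* at a step $i$ of $[z_0,z_{B-1}]$ is a triple $(s,p,q)$ with $s\in S_i$ and $p,q\in A_{i-1}$ such that $q$ is regular in $A_{i-1}$ and
$$s\in P_i(\lambda(q)),\qquad s\sim p,\qquad q\not\sim p .$$
Its *leader* is $\lambda(q)$.

**Lemma 7.3.** *For each leader, at most $2\ell-2$ blocks contain a conflict with that leader.*

*Proof.* Otherwise $\ell$ pairwise nonconsecutive blocks contain such conflicts. Denote them by $(s_j,p_j,q_j)$, at steps $i_1<\dots<i_\ell$.

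Let $j<j'$. By (D1) and $(\ast)$, both $s_j$ and $q_j$ have joined the leader's class before step $i_{j'}$. So both lie in $P_{i_{j'}}(s_{j'})$.

The edge $s_{j'}p_{j'}$ crosses at $t_{i_{j'}}$, so (D2) gives $s_j\sim p_{j'}$. If $s_{j'}p_j$ were an edge, it would cross at the same node, and (D2) would give $q_j\sim p_j$. This is false, so $s_{j'}\not\sim p_j$.

Thus $s_j\sim p_{j'}$ exactly when $j\le j'$. This pattern makes the vertices $s_j$ pairwise distinct, and likewise the vertices $p_j$. Also $s_j\ne p_{j'}$: they are adjacent if $j\le j'$, and otherwise $p_{j'}\in A_{i_j-1}$ while $s_j\notin A_{i_j-1}$. We have found a half-graph of order $\ell$, a contradiction. ∎

Group the first $B-1$ blocks into $2k\ell$ consecutive pairs. There are at most $k$ leaders, so some pair contains no conflict. Denote its blocks by $[a,b]$ and $[b,e]$.

### 7.3 Merging early

For $a<i\le e$, let $Z_i$ be the set of vertices regular in $A_{\min(i-1,\,b)}$. Put $Z_a=\emptyset$. Define
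$$\mu_i(v)=\begin{cases}\lambda(v)&\text{if }v\in Z_i,\\ v&\text{otherwise.}\end{cases}$$
Let $u,v\in A_i$ share a class of $P'_i$ exactly when $\mu_i(u)$ and $\mu_i(v)$ share a class of $P_i$. In words, each vertex of $Z_i$ moves to the class of its leader. Note that $P'_a=P_a$ and $|P'_i|\le|P_i|$.

**Lemma 7.4.** *Replacing $P_i$ by $P'_i$ for $a\le i\le e$ gives a derivation.*

*Proof.* **(D1).** No vertex of $S_i$ is moved at step $i$, so only the path needs checking. Let $a\le i<e$, and suppose $\mu_i(u)$ and $\mu_i(v)$ lie in a class $K$ of $P_i$.

If $i>b$, then $\mu_{i+1}=\mu_i$, so $u,v$ share a class of $P'_{i+1}$.

Suppose $i\le b$. We have $\mu_{i+1}=\mu_{i+1}\circ\mu_i$, and $Z_{i+1}$ is the set of vertices regular in $A_i$. Since $K$ consists of twins in $A_i$, it is disjoint from $Z_{i+1}$ or contained in it. In the first case $\mu_{i+1}$ fixes $K$ pointwise, and in the second it is constant on $K$. Either way, $u,v$ share a class of $P'_{i+1}$.

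Finally, $(\ast)$ shows that each $v\in Z_e$ shares a class of $R_e$ with $\lambda(v)$. Hence $P'_e\preceq R_e$.

**(D2).** Fix $a<i\le e$. For $v\in Z_i$, the vertices $v$ and $\lambda(v)$ are regular in $A_{i-1}$ and are twins in $A_{z_B}$. By Lemma 4.8(1), they are twins in $A_{i-1}$. So every $v\in A_{i-1}$ is a twin of $\mu_i(v)$ in $A_{i-1}$, and the classes of $P'_i|A_{i-1}$ consist of twins in $A_{i-1}$.

Take an edge $sv$ with $s\in S_i$ and $v\in A_{i-1}$. Let $u\in P'_i(s)$ and $v'\in P'_i(v)$. Since $s\sim\mu_i(v)$, the original (D2) gives $\mu_i(u)\sim\mu_i(v')$.

If one of $u,v'$ lies in $S_i$, it is fixed by $\mu_i$. The other is either also in $S_i$ or a twin of its image in $A_{i-1}$. Hence $u\sim v'$.

Otherwise $u,v'\in A_{i-1}$. Then $s\sim v'$, so $P_i(s)$ is complete to $\{v'\}$. If $u\notin Z_i$, then $u\in P_i(s)$, and so $u\sim v'$. If $u\in Z_i$ and $u\not\sim v'$, then $(s,v',u)$ is a conflict at step $i$. The choice of the two blocks excludes this. ∎

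In the new derivation, for every $i\in[a,b]$, the regular classes of $R_i$ are exactly the $\theta$ classes containing leaders. So $[a,b]$ is steady. The tree has not changed, so this interval still has at least $L_0$ active steps, and Theorem 4.5 reduces the alternation. Every construction above takes polynomial time. This proves Lemma 7.1 and Theorem 3. ∎

## Appendix. Expressions and derivations

A $k$-expression is a term over four operations on graphs with labels in $\{1,\dots,k\}$:

- create one vertex with a given label;
- take the disjoint union of two labeled graphs;
- for $i\ne j$, add every edge between a vertex labeled $i$ and a vertex labeled $j$;
- change every label $i$ to $j$.

It is an expression of $G$ if its value, with labels forgotten, is $G$.

*Proof of Proposition 3.2.* Given a $k$-expression, let $T$ be the tree of its unions. Let $P_t$ be the partition by labels immediately after the union at $t$. Vertices with equal labels keep equal labels, which gives (D1). An edge $uv$ crossing at $t$ is added by a later join. That join makes all of $P_t(u)$ adjacent to all of $P_t(v)$, which gives (D2).

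Conversely, take a derivation of width at most $k$. We show by induction that for every injective labeling of the classes of $P_t$, some $k$-expression builds $G[V_t]$ with these labels. This is clear for leaves.

Let $s$ be a child of $t$. Inside each class of $P_t$ that meets $V_s$, choose one class of $P_s$ and give it the prescribed label. Give the other classes of $P_s$ distinct labels not yet used on $V_s$, which is possible because $|P_s|\le k$. Build $G[V_s]$ with these labels by induction, and rename the additional labels to their prescribed values.

Take the union of the expressions for the two children. Then join each pair of labels between which an edge crosses at $t$. By (D2), the two labels are distinct and only edges of $G$ are added. The construction takes polynomial time. ∎
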